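\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathcal F}\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}\newcommand{\D}{\mathcal D}\newcommand{\CC}{\mathcal C}
\newcommand{\A}{\mathsf A}
\newcommand{\Sym}{\mathrm{Sym}}\newcommand{\Mod}{\mathrm{Mod}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\wt}{\widetilde}
\newtheorem{thmm}{Theorem}\renewcommand{\thethmm}{\Alph{thmm}}
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}[lema]{Proposition}
\newtheorem{cor}[lema]{Corollary}
\newtheorem{defin}[lema]{Definition}

\title[Topological moduli without rigidity]{Topological moduli of generalized curves\\ without transverse rigidity}
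\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that two topologically conjugate generalized curves on $(\C^2,0)$ are always conjugate by a homeomorphism that extends to the exceptional divisors of their reductions. In particular the projective holonomy representations, up to topological conjugacy, are topological invariants with no genericity assumption. This gives a group-graph description of the topological moduli space of every generalized curve. We then show that the formula of Mar\'in, Mattei and Salem for this space holds without their transverse rigidity hypothesis and without their restriction on the divisor.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\F$ be a non-reduced germ of singular holomorphic foliation on $(\C^2,0)$. We write $E_\F:(M_\F,\E_\F)\to(\C^2,0)$ for its minimal reduction and $\F^\sharp$ for the reduced foliation. All our foliations are \emph{generalized curves}: $\F^\sharp$ has no saddle-node. Dicritical components, nodes and non-linearizable saddles are allowed. As in \cite{MM3,MMS3}, topological conjugacies preserve the orientations of the ambient space and of the leaves.

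Mar\'in, Mattei and Salem \cite{MMS} classify the foliations with given divisor, Camacho--Sad indices and holonomy representations. Their computation concerns conjugacies that lift to the reductions and are holomorphic at the non-nodal singular points. To reach arbitrary conjugacies they assume that certain holonomy groups are topologically rigid, and they exclude one configuration of the divisor. Their later papers \cite{MMS2,MMS3} construct universal deformations and complete families, and the passage to arbitrary conjugacies is still made under generic hypotheses; see \cite[Theorem~A]{MMS3} and the Excellence Theorem of the survey \cite{Survey}. We remove these hypotheses.

\medskip
\noindent\textbf{MAIN RESULT.} {\itshape For all generalized curves:
\begin{enumerate}[(a)]
\item topologically conjugate germs are conjugate by a homeomorphism that extends to the exceptional divisors;
\item the marked topological types with given Camacho--Sad indices and holonomy representations form the image of a natural map between the cohomology sets of two group-graphs.
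\end{enumerate}
If the components with at least three singular points have non-abelian holonomy, and the local holonomies along the chains joining them are non-periodic, then this image is an abelian group
\[
\Big(F\oplus B\oplus\bigoplus_{j=1}^{l}\C^*/\alpha_j^{\Z}\oplus(\C^*)^{n}\Big)\Big/Z
\]
with $F$ and $Z$ finite, whether or not any holonomy group is rigid.}
\medskip

The factors are described in Theorem~\ref{C}. We also give a foliation of finite type whose topological moduli space is an elliptic curve with two annuli collapsed to points. So the group structure of \cite{MMS} does not survive in general.

\section{Statement of results}

\subsection{Lifting of topological conjugacies}
A singular point of $\F^\sharp$ is a \emph{node} if its Camacho--Sad index is real and positive. It is a \emph{corner} if it lies on two components of $\E_\F$. Remove from $\E_\F$ the dicritical components and the nodal corners. The closures of the connected components of what remains are the \emph{cut-components}. An invariant component is \emph{branching} if it carries at least three singular points. The two hypotheses of \cite{MMS} are the following.
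\begin{itemize}
\item[(TR)] Every cut-component with a branching component contains a component whose holonomy group is topologically rigid, that is, all its topological conjugacies to other subgroups of $\mathrm{Diff}(\C,0)$ are conformal.
\item[(TC)] Every connected component of the union of the invariant components contains a component whose number of singular points is not two.
\end{itemize}
Neither is assumed in this paper.

\begin{thmm}\label{A}
If two generalized curves $\F$ and $\G$ are topologically conjugate, then there is a germ of homeomorphism $(M_\F,\E_\F)\to(M_\G,\E_\G)$ conjugating $\F^\sharp$ to $\G^\sharp$.
\end{thmm}

Restricting this homeomorphism to transversals gives at once:

\begin{cor}\label{CS}
In this situation there is a homeomorphism $\E_\F\to\E_\G$ through which the holonomy representations of corresponding invariant components are topologically conjugate.
\end{cor}

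Cerveau and Sad \cite{CeS} conjectured the invariance of the projective holonomy for generic generalized curves. It was proved, with analytic conjugacies and under rigidity assumptions, in \cite{Ma}, \cite{MM3} and \cite[Appendix]{MMS}. Rosas \cite{R} obtained, under other hypotheses, conjugacies that extend to parts of the divisor. Corollary~\ref{CS} is the form of the conjecture with no generic hypothesis. Paul's classification of logarithmic foliations \cite{P} shows that analytic conjugacies cannot be expected in it.

\subsection{The topological moduli space}
Fix $\F$. A \emph{marked foliation} is a pair $(\G,g)$, where $g:\E_\F\to\E_\G$ is an orientation preserving homeomorphism that respects singular sets and self-intersections. We call $(\G_1,g_1)$ and $(\G_2,g_2)$ \emph{equivalent} if some topological conjugacy from $\G_1^\sharp$ to $\G_2^\sharp$ restricts on the divisors to a map isotopic to $g_2g_1^{-1}$, relative to the singular points. No holomorphy is required. By Theorem~\ref{A}, two germs that can be marked are topologically conjugate if and only if they have equivalent markings.

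Let $\SL(\F)$ be the set of the $(\G,g)$ such that $g$ preserves the Camacho--Sad indices and the analytic classes of the holonomy representations. The \emph{topological moduli space} $\Mod^0(\F)$ is the set of equivalence classes in $\SL(\F)$.

Let $\A$ be the disjoint union of the dual trees of the cut-components. It carries the group-graph $\Sym$ of holomorphic transverse symmetries of \cite{MMS}. In Section~\ref{secsym} we embed $\Sym$ in a group-graph $\Sym^0$ of continuous symmetries.

\begin{thmm}\label{B}
For every generalized curve $\F$, the set $\Mod^0(\F)$ is in natural bijection with the image of
\[
\iota:H^1(\A,\Sym)\longrightarrow H^1(\A,\Sym^0).
\]
\end{thmm}

\subsection{Weakly non-degenerate foliations}
A \emph{singular chain} is a path $D_0,\dots,D_\ell$ in $\A$, with $\ell\ge1$, whose ends are branching and whose other vertices carry exactly two singular points.

\begin{defin}
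The foliation $\F$ is \emph{weakly non-degenerate} if every branching component has non-abelian holonomy and the local holonomies at the corners of every singular chain are non-periodic.
\end{defin}

The non-degenerate foliations of \cite{MMS} are those that also satisfy (TR).

\begin{thmm}\label{C}
If $\F$ is weakly non-degenerate, then $\iota$ is injective and
\[
\Mod^0(\F)\simeq\Big(F\oplus B\oplus\bigoplus_{j=1}^{l}\C^*/\alpha_j^{\Z}\oplus(\C^*)^{n}\Big)\Big/Z .
\]
Here $F$ and $Z$ are finite, $\alpha_j\in\C^*$, and $l$ and $n$ count the linearizable and the resonant normalizable singular chains. The group $B$ has one summand for each non-resonant non-linearizable chain; this summand is the quotient of a totally disconnected subgroup of $\mathbb U(1)$ by a cyclic group.
\end{thmm}

These foliations have finite type in the sense of \cite{MMS}. The finite dimensional family of \cite[\S10]{MMS} therefore meets every class in $\SL(\F)$, see \cite[Theorem~C]{MMS3}, and Theorem~\ref{C} computes its quotient. Thus both assertions of the main result of \cite{MMS} hold without (TR) and (TC).

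\medskip
The plan of the proof of Theorem~\ref{A} comes from \cite{MM3}: work in the universal covering of the complement of the separatrices, start from a separatrix, and move along the divisor. In \cite{MM3} each singular point is crossed by holomorphic extension, and this is where rigidity is needed. Section~\ref{secloc} replaces that step by an extension result for merely continuous conjugacies. Section~\ref{secsep} proves the property of the leaves that we need, and Section~\ref{secA} proves Theorem~\ref{A}. Theorems~\ref{B} and~\ref{C} are proved in Sections~\ref{secsym} and~\ref{secnd}. Section~\ref{secex} contains two examples.

\section{Local conjugacies}\label{secloc}

\subsection{Blocks}
An \emph{adapted curve} is an invariant curve $S=\{f=0\}$ made of all the isolated separatrices and of at least three separatrices through each dicritical component. By \cite{CLS} (see also \cite[\S1.2]{Survey}), $E_\F$ is the minimal desingularization of $S$. Put $\D=E_\F^{-1}(S)$. By minimality, a compact component with at most two double points of $\D$ has self-intersection $\le-2$, and some component has at least three double points.

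Around each double point $s$ choose a small closed bidisc $P_s=\{|x|,|y|\le1\}$ in which $\D=\{xy=0\}$ and the foliation is given by
\[
X=x\partial_x+\mu(x,y)\,y\partial_y,\qquad \mu(0,0)=\lambda .
\]
If $s$ is a node we take $\mu\equiv\lambda$, by Poincar\'e's theorem. If $s$ lies on a dicritical component we take $\mu\equiv0$, that component being $\{x=0\}$. Otherwise $\lambda\notin\R_{\ge0}$ and we call $s$ \emph{non-nodal}. We then take $P_s$ so small that, for either order of the coordinates, some $\kappa\in\C$ satisfies
\begin{equation}\label{kappa}
\re\kappa<0<\re(\kappa\mu)\quad\text{on }P_s .
\end{equation}

For a component $D$ of $\E_\F$, let $D^\circ$ be the closure of $D\setminus\bigcup P_s$. Choose a smooth tubular neighborhood $N_D\to D^\circ$ that coincides over each boundary circle with the solid torus $\{|x|=1\}$ or $\{|y|=1\}$ of the adjacent $P_s$. If $D$ is dicritical, the fibres are chosen to be leaves. The $P_s$ and the $N_D$ are the \emph{blocks}, and $W$ is their union. We truncate $\D$ to $\D\cap W$.

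For $Y\subset W$ put $Y^*=Y\setminus\D$ and $Y_\varepsilon=Y^*\cap\{|f\circ E_\F|\le\varepsilon\}$. ``Near $\D$'' means in $W_\varepsilon$ for small $\varepsilon$, or over this set in a covering. Maps defined on blocks are germs along $\D$. The group $\Gamma=\pi_1(W^*)$ is the local fundamental group of the complement of $S$.

Primes refer to a second foliation. A \emph{plumbing map} $\Theta:W\to W'$ is a homeomorphism that is the identity in the charts of the $P_s$ and is, on each $N_D$, a bundle isomorphism preserving the orientations of base and fibres.

\subsection{Extension across a singular point}
Consider two blocks $P=P_s$ and $P'$. Put $N_1=\{|x|=1\}$, $\Delta_1=\{x=1\}$, $N_2=\{|y|=1\}$ and $\Delta_2=\{y=1\}$. The leaves in $N_1$ are the orbits of the real flow $\sigma_t$ of $iX$. Its return map on $\Delta_1$ is the holonomy $h_1$. In the coordinate $\zeta=\log y$, the flow determines the lift $\wt h_1(\zeta)=\zeta+2\pi i\lambda+o(1)$.

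A \emph{boundary conjugacy} is a homeomorphism $\Phi_1:N_1\to N_1'$ that preserves $x$, the orientation of the fibres and the foliations. By restriction to $\Delta_1$, it amounts to an orientation preserving topological conjugacy from $h_1$ to $h_1'$. We call it \emph{framed} if $(y\circ\Phi_1)/y$ has a continuous logarithm on $N_1^*$. This means that $\Phi_1$ induces the identity of $\pi_1(N_1^*)=\Z^2$, or again that the lifts of $\Phi_1|_{\Delta_1}$ conjugate $\wt h_1$ to $\wt h_1'$. The same terms apply to $N_2$.

\begin{lema}\label{node}
If $s$ is a node and a framed boundary conjugacy exists, then $\lambda'=\lambda$.
\end{lema}
\begin{proof}
Let $\wt\phi$ lift $\Phi_1|_{\Delta_1}$. The function $\wt\phi(\zeta)-\zeta$ is periodic, hence bounded, on each vertical line, and $\wt h_1(\zeta)=\zeta+2\pi i\lambda$ preserves these lines. So $(\wt h_1')^{m}(\wt\phi(\zeta))=2\pi i\lambda m+O(1)$. If $\re\zeta$ is very negative, every step of this orbit is arbitrarily close to $2\pi i\lambda'$.
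\end{proof}

For holomorphic conjugacies and equal indices, the next extension is due to Mattei and Moussu \cite{MaMo}. The topological classification of hyperbolic and of resonant singularities is in \cite{G} and \cite{CaS}. Here $\Phi_1$ is prescribed and may spiral without bound near the axis, and we need control on both boundaries.

\begin{prop}[Extension]\label{ext}
Let $s$ and $s'$ be non-nodal. Every framed boundary conjugacy $\Phi_1$ extends to a conjugacy $\Phi:P\to P'$ that preserves each axis and restricts on $N_2$ to a framed boundary conjugacy $\Phi_2$. Moreover $\Phi_2$ can be replaced by its composition with any power of the holonomy.
\end{prop}

\begin{proof}
\emph{Step 1: the collar.} By \eqref{kappa}, along the real flow of $\kappa X$ the function $\log|x|$ decreases and $\log|y|$ increases, at speeds between two positive constants. So every point of $P^*$ lies on a trajectory going from $N_1^*$ to $N_2^*$. Along it, $|\log|xy||$ is comparable to the total travel time. Hence a point tends to the axes if and only if its whole trajectory does. Let $R:N_1^*\to N_2^*$ be the resulting homeomorphism and put $\vartheta=\arg y\circ R$.

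Write $R(\sigma_tp)=\exp((it+\kappa T(t))X)(p)$, with $T$ real. Differentiating $\log y$ gives $i\dot\vartheta=(i+\kappa\dot T)\mu$. Divide by $\kappa\mu$ and take imaginary parts:
\begin{equation}\label{mono}
\frac{d}{dt}\vartheta(\sigma_tp)=\frac{\re(1/\kappa)}{\re(1/(\kappa\mu))}\le-c<0 .
\end{equation}
The same holds in $P'$.

\emph{Step 2: sliding along the leaves.} Since $\Phi_1$ is framed, $\vartheta'\circ\Phi_1-\vartheta$ has a continuous real determination $b$ on $N_1^*$. Put
\[
G_p(t)=b(p)+\int_0^t d\vartheta'(\sigma'_u\Phi_1p)=b(\sigma_tp)+\int_0^t d\vartheta(\sigma_up).
\]
Fix a small $r>0$. Let $I$ be the largest interval containing $0$ on which $|y(\sigma_tp)|\le r$. By the first expression and \eqref{mono}, $G_p$ decreases with slope at most $-c$. So it has the sign of $-t$ near an infinite end of $I$.

At a finite end $t$, the point $\sigma_tp$ lies on the compact torus $\{|y|=r\}$. There $|b|$ is bounded by a constant independent of $p$. Also $|t|\ge\log(r/|y(p)|)/\max|\mu|$. By the second expression, $G_p(t)$ again has the sign of $-t$ once $|y(p)|$ is small.

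Hence $G_p$ has a unique zero $\tau(p)$, interior to $I$ and continuous in $p$. By uniqueness it does not change when $r$ decreases. Therefore \emph{the whole orbit segment from $p$ to $\sigma_{\tau(p)}p$ tends to the axis with $p$}.

Put $K_u(p)=\sigma_{u\tau(p)}p$ for $u\in[0,1]$. We have
\[
G_p\big(t+\tau(\sigma_tp)\big)=\int_0^td\vartheta(\sigma_{t'}p).
\]
So $t+\tau(\sigma_tp)$ is strictly increasing in $t$, and so is $t+u\tau(\sigma_tp)$. Suppose that $K_u(p)=K_u(q)$. Then $q=\sigma_tp$ with $t=u\tau(p)-u\tau(q)$, along an orbit segment near the axis. Thus $t+u\tau(\sigma_tp)=u\tau(p)$, which forces $t=0$. The map $K_u$ is therefore injective, and open by invariance of domain. For small $r$, the boundary in $N_1^*$ of $K_u(\{0<|y|\le r\})$ lies in $K_u(\{|y|=r\})$. So this image contains a punctured neighborhood of the axis independent of $u$. Hence $(K_u)$ is an isotopy of germs along the leaves.

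As $G_p(\tau(p))=0$, the map $\Phi_2=R'\Phi_1K_1R^{-1}$ preserves $\arg y$. It is a boundary conjugacy on $N_2$, and it acts trivially on $\Z^2$. Adding a multiple of $2\pi$ to $b$ composes it with an arbitrary power of the holonomy.

\emph{Step 3: interpolation.} Let $\mathrm{cl}:[-\infty,\infty]\to[-1,1]$ be the nearest point retraction. On $P\setminus\{0\}$, and likewise on $P'\setminus\{0\}$, put
\[
v=\big(1+\max(|x|,|y|)\big)\,\mathrm{cl}\big(\log_2|y/x|\big).
\]
On each trajectory near the axes, $v$ increases strictly from $-2$ to $2$. This gives coordinates $(p,v)\in N_1^*\times[-2,2]$, in which the leaves are the products of the orbits of $\sigma$ with $[-2,2]$. Define
\[
\Phi(p,v)=\big(\Phi_1K_{u(v)}(p),\,v\big),\qquad u(v)=\tfrac12\big(1+\mathrm{cl}(v)\big).
\]
This is a conjugacy off the axes. It restricts to $\Phi_1$ and $\Phi_2$, and it sends points tending to the axes to points tending to the axes.

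Near a point $(x_0,0)$ with $x_0\ne0$ we have $v=-1-|x|$ and $u(v)=0$. There $\Phi$ is obtained by flowing back to $N_1$, applying $\Phi_1$, and flowing forward to the same value of $|x|$. The times are bounded, so $\Phi$ extends continuously, by a homeomorphism of the punctured $x$-axis. The same argument with $\Phi_2$ applies to the $y$-axis. Finally, a sequence tending to the axes tends to the origin if and only if $\limsup|v|\le1$. So $\Phi$ extends to the origin as a homeomorphism.
\end{proof}

\subsection{Traces}
Let $s$ be a singular point, $\wt P$ the universal covering of $P^*$, and $\HH_j\subset\wt P$ a lift of $\Delta_j^*$. A leaf of $\wt P$ meets $\HH_j$ at most once. At a node this is clear from the linear model. Otherwise Step 1 retracts the leaf into the lift of $N_j^*$, where $\arg x$ (for $j=1$) or $\arg y$ (for $j=2$) is single valued and strictly monotone on leaves.

A \emph{local conjugacy} is a germ $\Psi$ at $s$ of topological conjugacy that preserves each axis. It preserves the oriented meridians, so its lifts $\wt\Psi$ commute with the deck group $\Z^2$. Move $\HH_j$ by holonomy to a transversal near $s$, apply $\wt\Psi$, and return to $\HH_j'$ along the leaves. The resulting germ $\wt\phi_j$ commutes with the translation by $2\pi i$ and conjugates $\wt h_j$ to $\wt h_j'$. So it defines a framed boundary conjugacy. Changing $\wt\Psi$ changes the latter by a power of the holonomy. Its class modulo these powers is the \emph{$j$-th trace} of $\Psi$.

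Traces are compatible with composition. The map $\Phi$ of Proposition~\ref{ext} has traces $\Phi_1$ and $\Phi_2$.

\begin{lema}\label{trace}
At a non-nodal point, each trace of a local conjugacy determines the other.
\end{lema}
\begin{proof}
It suffices to treat an automorphism with trivial first trace. Choose $\wt\Psi$ with $\wt\phi_1=\mathrm{id}$. It fixes the leaves that meet $\HH_1$ near the axis, hence also their images by the deck group. By Step 1, applied in a small bidisc, these include the leaves through all points near $s$. Since such a leaf meets $\HH_2$ at most once, $\wt\phi_2=\mathrm{id}$.
\end{proof}

\subsection{Gluing}
\begin{defin}
Let $\Theta$ be a plumbing map under which the dicritical components correspond. A \emph{coherent system over $\Theta$} consists of conjugacies $\Phi_D:N_D\to\Theta(N_D)$ covering $\Theta|_{D^\circ}$, one for each invariant component $D$ of $\E_\F$, with two properties. Each $\Phi_D$ is framed on every boundary solid torus. At each non-nodal corner $D\cap D'$, the maps $\Phi_D$ and $\Phi_{D'}$ represent the two traces of one local conjugacy.
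\end{defin}

\begin{prop}\label{glue}
A coherent system extends to a conjugacy from $\F^\sharp$ to $\G^\sharp$ whose restriction to $\E_\F$ is isotopic to that of $\Theta$, relative to the singular points.
\end{prop}
\begin{proof}
By Lemma~\ref{node}, applied in both directions, $\Theta$ matches nodes with nodes of the same index. We fill in the non-nodal blocks by Proposition~\ref{ext}. At a corner, Lemma~\ref{trace} and the last sentence of that proposition let us match both boundary values.

At a node we argue as in \cite[\S8.5]{MM3}. The germ $\phi=\Phi_D|_{\Delta_1}$ commutes with an irrational rotation, hence with all rotations. Extend it to a homeomorphism of the closed unit disc that commutes with rotations and is the identity on the boundary. On $\{|y|\le|x|^\lambda\}$ use the conjugacy
\[
(x,y)\longmapsto\big(x,\ |x|^\lambda\phi(y/|x|^\lambda)\big),
\]
which is the identity on $\{|y|=|x|^\lambda\}$. On the rest of $P_s$ use the symmetric formula if $s$ is a corner, and the identity if it is not.

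Where $D$ meets a dicritical component, extend $\phi$ to a homeomorphism of the disc equal to the identity near the boundary, and use $(x,\phi(y))$. On all the remaining blocks use $\Theta$.

On $\E_\F$ the resulting map differs from $\Theta$ only inside discs, by homeomorphisms that fix centre and boundary. Alexander's trick gives the isotopy.
\end{proof}

\section{Separation of the leaves}\label{secsep}

Let $\wt W$ be the universal covering of $W^*$, and $\wt W_\varepsilon$ the preimage of $W_\varepsilon$. The function $f\circ E_\F$ has positive winding number on every meridian. So meridians have infinite order, and each lift of a punctured fibre of $N_D$ is a \emph{half-plane}.

\begin{prop}\label{sep}
There is $\varepsilon>0$ such that every leaf of $\wt W_\varepsilon$ meets every half-plane over an invariant component at most once.
\end{prop}

This is a form of the foliated $1$-connectedness of transversals, proved by assembling blocks in \cite{MM1,MM4,T}. We need it over every invariant component, but with no control on the shape of the neighborhoods. This allows a short direct proof.

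The first lemma is known \cite{ORV,MM4}; the argument is in the spirit of \cite{To}.

\begin{lema}\label{separatrix}
Every cut-component $\CC$ meets a branch of $S$ at a non-nodal point.
\end{lema}
\begin{proof}
Otherwise the Camacho--Sad formula gives $D\cdot D\ge-\sum|\lambda_{D,s}|$ for each $D\subset\CC$. The sum runs over the corners $s=D\cap D'$ with $D'\subset\CC$, and $\lambda_{D,s}$ is the index along $D$. Since $\lambda_{D,s}\lambda_{D',s}=1$ and $\CC$ is a tree, there are $a_D>0$ with $a_{D'}/a_D=|\lambda_{D,s}|$. Then $(\sum a_DD)^2\ge0$, which contradicts negative definiteness.
\end{proof}

\subsection{Limbs and their fundamental groups}
Root the tree of blocks at the block of a branch $S_0$ of $S$. A \emph{limb} $Y$ is the union of a block and of all the blocks beyond it. We write $\partial Y$ for the solid torus along which it is attached; $\partial W$ is the solid torus around $\partial S_0$. Put $\Gamma_Y=\pi_1(Y^*)$, and let $\wt Y$ be the universal covering of $Y^*$. A limb is \emph{dead} if it is a chain of blocks ending with a block $N_D$.

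Let $Y=N_D\cup Y_1\cup\dots\cup Y_k$, where the $Y_i$ are the limbs attached to $N_D$. The surface $D^\circ$ is a disc with $k$ holes. It retracts onto the union of its inner boundary circles and of a star $\mathsf T$ joining them to a point $o$ of the outer circle. By van Kampen's theorem,
\begin{equation}\label{amalg}
\Gamma_Y=\Gamma_{Y_1}*_{\langle c\rangle}\cdots*_{\langle c\rangle}\Gamma_{Y_k},
\end{equation}
where $c$ is the meridian of $D$. Let $\gamma_i\in\Gamma_{Y_i}$ be a loop over the $i$-th inner circle. It commutes with $c$. The image of $\pi_1(\partial Y^*)$ is generated by $c$ and $\gamma_0=\gamma_1\cdots\gamma_k$.

The Bass--Serre tree of \eqref{amalg} has two kinds of vertices: the half-planes over $o$, and the copies of the $\wt Y_i$. Let $\HH$ be the base half-plane. Its stabilizer is $\langle c\rangle$.

\begin{lema}\label{groups}
\begin{enumerate}[(1)]
\item We have $\gamma_i\notin\langle c\rangle$ for $1\le i\le k$. For every limb $Y$ that is not dead, $\pi_1(\partial Y^*)\to\Gamma_Y$ is injective.
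\item Let $\Pi=\pi_1(\partial W^*)\subset\Gamma$. If $g\in\Gamma$ normalizes $\Pi$ and acts on it with determinant $1$, then $g\in\Pi$.
\end{enumerate}
\end{lema}
\begin{proof}
(1) We use induction from the ends of the tree. If $Y_i$ is not dead, $\gamma_i\notin\langle c\rangle$ follows from injectivity for $Y_i$. If it is dead, number its components $D_1,\dots,D_m$ from the end, and put $D_{m+1}=D$. Then $\Gamma_{Y_i}=\Z$. The meridian of $D_j$ is the integer $n_j$, where $n_0=0$, $n_1=1$ and $n_{j+1}=-(D_j\cdot D_j)n_j-n_{j-1}$. This sequence increases strictly because $D_j\cdot D_j\le-2$. So $\gamma_i\equiv n_m\not\equiv0$ modulo $c=n_{m+1}$.

Injectivity is clear for a limb reduced to one block $P_s$. It persists when we add a block $P_s$, or a block $N_D$ with $k=1$, because these are collars. If $k\ge2$, then $\gamma_0$ is cyclically reduced of length $k$. It therefore translates a line $L$ of the tree, which passes through $\HH,\gamma_1\HH,\gamma_1\gamma_2\HH,\dots$ The element $c$ has infinite order and fixes $L$ pointwise. Injectivity follows.

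(2) Removing collars, we replace $W$ by the first limb with $k\ge2$. Then $L$ is the only $\Pi$-invariant line. So $g$ preserves $L$ and normalizes $\langle c\rangle$. It fixes $c$, because conjugation preserves the winding number of $f\circ E_\F$. Having determinant $1$, it preserves the direction of $L$. It also preserves the labels $1,\dots,k$ of the vertices. Hence it acts on $L$ as a power of $\gamma_0$, and $g\in\Pi$.
\end{proof}

\subsection{Proof of Proposition~\ref{sep}}
It is enough to treat the half-planes over one cut-component $\CC$. Take as root a branch given by Lemma~\ref{separatrix}. We consider $W$ and the limbs $Y$ for which $\partial Y$ lies over $\CC$. We prove by induction the first statement below for all of them, and the second for those that are not dead.
\begin{itemize}
\item[(S)] For some $\varepsilon$, each leaf of $\wt Y_\varepsilon$ meets each half-plane over $\CC$ at most once.
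\item[(R)] For every $\delta$ there is $\varepsilon$ with the following property. If two points of one lift of $\partial Y^*$ lie on a leaf of $\wt Y_\varepsilon$, then they are joined by a leafwise path over $(\partial Y)_\delta$.
\end{itemize}
By holonomy transport, (S) need only be checked over one point of each $D^\circ$. Also (R) implies (S) for the half-planes in $\partial Y$. Indeed, by Lemma~\ref{groups}(1) a lift of $\partial Y^*$ is simply connected, so the angle of the base circle is single valued on it and strictly monotone on leaves.

\emph{Dead limbs.} All their components are invariant, and the Camacho--Sad formula makes all their indices negative. By Step 1 of Proposition~\ref{ext}, near $\D$ the limb retracts along the leaves onto its last block, whose base is a disc. A transverse coordinate on that block thus extends to a holomorphic first integral $u$ on $Y_\varepsilon$. It has no zero and tends to $0$ at $\D$. On each fibre, $u$ is a power of a coordinate. So $\log u$, which is single valued on $\wt Y_\varepsilon$ and constant on leaves, is injective on each half-plane. This proves (S).

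\emph{Limbs beginning at a node or at a point of a dicritical component.} Let $\partial Y=N_1\subset P_s$. A leaf that meets $N_1$ near $\D$ stays in a set $\{|y|=r|x|^\lambda\}\subset P_s$ with $r$ small. The retraction $(x,y)\mapsto(x/|x|,y/|x|^\lambda)$ along the leaves proves (R), hence (S). There are no other half-planes over $\CC$ in such a limb.

\emph{Collars.} Suppose that $Y$ begins with a non-nodal $P_s$, or with $N_D$ and $k=1$. Near $\D$, this block is the foliated product of $\partial Y^*$ with an interval. If it is all of $Y$, (R) follows. Otherwise (R) and (S) pass from the next limb to $Y$.

\emph{The case $k\ge2$.} Choose $\varepsilon$ so that (S) holds for all the $Y_i$. Lift the star $\mathsf T$ to the leaves from each point of a punctured disc of radius $\eta$ in the fibre over $o$. Let $U$ be the union of these stars and of the $(Y_i)_\varepsilon$. Take $\eta$ so small that, from the end of any star, one turn in either direction along the leaf in $\partial Y_i$ stays in $(Y_i)_\varepsilon$. The retraction of $D^\circ$ lifts to the leaves and pushes $Y_{\varepsilon'}$ into $U$ for small $\varepsilon'$. So it suffices to study leafwise paths in the preimage $\wt U\subset\wt Y$.

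Such a path gives a finite chain in which stars alternate with leaves of copies of the $(\wt Y_i)_\varepsilon$. This chain projects to a walk in the Bass--Serre tree. Choose a shortest chain between two given points. Its walk cannot backtrack at a half-plane, because a star meets each adjacent copy in one point. It cannot backtrack at a copy of $\wt Y_i$, because by (S) the two stars involved would coincide. So the walk is a geodesic. In particular, two points in one copy of $\wt Y_i$ are joined within that copy. This proves (S) for $Y$.

To prove (R), move the two points by less than one turn in $\partial Y$, so that they lie on $\HH$ and on $\gamma_0^m\HH$ with $m\ge0$. The shortest chain between them follows $L$. It passes through stars based at points $\zeta_0,\dots,\zeta_{km}$ of $\HH,\gamma_1\HH,\dots,\gamma_0^m\HH$, all over the disc of radius $\eta$. Starting from the star of $\zeta_{j-1}$, make one turn in the relevant $\partial Y_i$. This path stays in $(\wt Y_i)_\varepsilon$, so by (S) it ends on the star of $\zeta_j$. Thus $\zeta_{(j+1)k}$ is obtained from $\zeta_{jk}$ by lifting the product of the $k$ inner loops. If $\eta$ is small enough in terms of $\delta$, it is also obtained by one turn over $(\partial Y)_\delta$. This proves (R).

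The proposition is (S) for $Y=W$.\qed

\section{Proof of Theorem~\ref{A}}\label{secA}

We use the Marking Theorem of Mar\'in and Mattei \cite[Theorem~A]{MM2}, as stated in \cite[\S1]{MM3} and \cite[\S1.2]{Survey}.

\smallskip
{\itshape Let $\psi$ be a germ of homeomorphism of $(\C^2,0)$ that sends a curve $S$ to a curve $S'$ and preserves the orientations. Then there is a homeomorphism between neighborhoods of the total transforms, in the minimal desingularizations, that is holomorphic near the double points and compatible with the disc fibrations elsewhere. It matches the branches as $\psi$ does. It induces the same isomorphism as $\psi$ between the fundamental groups of the complements, up to an inner automorphism.}
\smallskip

Charts and tubular neighborhoods are unique up to isotopy, so this homeomorphism may be taken to be a plumbing map.

\smallskip
\emph{Step 1: setting.} Let $\psi$ conjugate $\F$ to $\G$. It sends separatrices to separatrices, by the Remmert--Stein theorem. Let $n_0$ bound the numbers of isolated separatrices of $\F$ and $\G$. Choose $S$ so that $S$ and $S'=\psi(S)$ are adapted and have more than $n_0$ branches through every dicritical component. Choose the blocks so that $\psi(W^*)\subset W'^*$, and let $\Theta$ be the plumbing map given above. The dicritical components correspond under $\Theta$, since they are those that meet more than $n_0$ branches.

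Choose lifts $\wt\psi$ and $\wt\Theta$ that are equivariant for the same isomorphism $\rho:\Gamma\to\Gamma'$. Fix $\varepsilon$ as in Proposition~\ref{sep} for $\G$. Write $p\sim q$ if $p$ and $q$ lie on one leaf of $\wt W'_\varepsilon$. Note that $\psi(W_\delta)\subset W'_\varepsilon$ for small $\delta$.

Let $N$ be a boundary solid torus of a block. We say that a boundary conjugacy $\Phi:N\to\Theta(N)$ \emph{follows $\psi$} if it is framed and if, on some lift $\wt N$ of $N^*$, it has a lift
\[
\wt\Phi:\wt N\to\wt\Theta(\wt N)\quad\text{with}\quad\wt\Phi(p)\sim\wt\psi(p)\ \text{ near }\D .
\]
We construct a coherent system on each cut-component $\CC$ separately.

\emph{Step 2: starting from a separatrix.} Let $S_0$ be a branch given by Lemma~\ref{separatrix}. Write $S_0=\{y=0\}$ in its block and put $N=N_1$. Since $\psi$ preserves the orientation of $S_0$, the function $(x'\circ\psi)/x$ has a bounded continuous logarithm on $N$, near the axis. Move $\psi(p)$ by the flow of $X'$, for a complex time equal to minus this logarithm. This gives a boundary conjugacy $\Phi:N\to\Theta(N)$, homotopic to $\psi|_N$ along the leaves. Lifting the homotopy gives a $\rho$-equivariant lift $\wt\Phi\sim\wt\psi$.

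Let $\wt N$ be a lift of $N^*$, with stabilizer $\Pi$. Write $\wt\Phi(\wt N)=g\,\wt\Theta(\wt N)$. Both $\wt\Phi(\wt N)$ and $\wt\Theta(\wt N)$ have stabilizer $\rho(\Pi)$, so $g$ normalizes this group. The isomorphisms induced by $\Phi$ and $\Theta$ on $\pi_1(N^*)\simeq\Pi$ differ by conjugation by $g$. Both maps preserve the orientations of base and fibres, so this conjugation has determinant $1$. By Lemma~\ref{groups}(2), $g\in\rho(\Pi)$. Hence $\wt\Phi(\wt N)=\wt\Theta(\wt N)$ and $\Phi$ is framed. So $\Phi$ follows $\psi$.

\emph{Step 3: crossing a non-nodal point.} Suppose that $\Phi_1$ follows $\psi$ on one side $N_1$ of a non-nodal block $P_s$. By Lemma~\ref{node} applied to $\Phi_1^{-1}$, the singular point $\Theta(s)$ is non-nodal. Extend $\Phi_1$ to $\Phi$ by Proposition~\ref{ext}. Extend $\wt\Phi_1$ to a lift $\wt\Phi$ on the lift of $P_s^*$ that contains $\wt N_1$. This lift of $P_s^*$ contains a single lift $\wt N_2$ of $N_2^*$, and the same is true in the target. So $\wt\Phi(\wt N_2)=\wt\Theta(\wt N_2)$. Each $p\in\wt N_2$ near $\D$ is joined to some $q\in\wt N_1$ by a trajectory near $\D$. Therefore
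\[
\wt\Phi(p)\sim\wt\Phi(q)\sim\wt\psi(q)\sim\wt\psi(p),
\]
and $\Phi_2$ follows $\psi$.

\emph{Step 4: spreading along a component.} Suppose that $\Phi_2$ follows $\psi$ on a boundary solid torus of $N_D$, with $D\subset\CC$. Call a half-plane $\HH$ over $D^\circ$ \emph{good} if there is an orientation preserving germ of homeomorphism between the corresponding fibres with a lift
\[
\wt\phi_\HH:\HH\to\wt\Theta(\HH),\qquad\wt\phi_\HH(\zeta)\sim\wt\psi(\zeta)\ \text{ near }\D .
\]
By Proposition~\ref{sep}, the germ $\wt\phi_\HH$ is unique.

A half-plane $\HH\subset\wt N_2$ is good. Indeed $\wt\Phi_2(\HH)$ and $\wt\Theta(\HH)$ lie over the same fibre and in the same lifted solid torus, so it suffices to compose $\Phi_2$ with a power of the holonomy. Goodness propagates along any path $\alpha$ in $D^\circ$, by composing with the holonomies along $\alpha$ and $\Theta\circ\alpha$. It is also invariant under $\Gamma$, with $\wt\phi_{\gamma\HH}=\rho(\gamma)\wt\phi_\HH\gamma^{-1}$. So all half-planes over $D^\circ$ are good.

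By uniqueness, the $\wt\phi_\HH$ descend to one map on each fibre, and these maps commute with holonomy transport. They define a conjugacy $\Phi_D:N_D\to\Theta(N_D)$ covering $\Theta|_{D^\circ}$, with a $\rho$-equivariant lift $\wt\Phi_D$.

Over a boundary solid torus $\{|x|=1\}$, integrate $dy'/y'$ from $\wt\Theta(p)$ to $\wt\Phi_D(p)$ inside their common half-plane. The result is continuous and $\Gamma$-invariant. It is thus a logarithm of $(y'\circ\Phi_D)/y$, and $\Phi_D$ is framed. So $\Phi_D$ follows $\psi$ on every boundary solid torus. On the initial one it differs from $\Phi_2$ by a power of the holonomy.

\smallskip
Starting from Step 2 and alternating Steps 3 and 4, we cover the tree $\CC$. The maps $\Phi_D$ obtained on all the cut-components form a coherent system. Proposition~\ref{glue} ends the proof.\qed

\section{Topological symmetry group-graph}\label{secsym}

Following \cite[\S3]{MMS}, a \emph{group-graph} $G$ over $\A$ consists of groups $G_D$ and $G_s$ attached to the vertices and edges, with morphisms $\rho_D^s:G_D\to G_s$ for $s\in D$. Orient each edge $s$, say from $D$ to $D'$. Then $H^1(\A,G)$ is the quotient of $\prod_sG_s$ by the action of $\prod_DG_D$ given by
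\[
c_s\longmapsto\rho_D^s(a_D)^{-1}\,c_s\,\rho_{D'}^s(a_{D'}).
\]

\begin{defin}
The group $\Sym^0_D$ consists of the topological automorphisms of $\F^\sharp|_{N_D}$ that preserve each fibre and are framed on every boundary solid torus. The group $\Sym^0_s$ consists of the local automorphisms at $s$, modulo those with trivial traces. The morphism $\rho_D^s$ sends $a$ to the class whose trace on the side of $D$ is $a$.
\end{defin}

This class exists by Proposition~\ref{ext} and is unique by Lemma~\ref{trace}. We also view elements of $\Sym^0_D$ as germs on one fibre that commute with the holonomy group $H_D$.

Let $\Sym\subset\Sym^0$ be formed by the elements that are holomorphic on transversals. A holomorphic conjugacy between the holonomies of two non-nodal singularities with the same index is framed, and it is a trace of a holomorphic local conjugacy. For saddles this is \cite{MaMo}, and otherwise it follows from linearization. By Lemma~\ref{trace}, one trace of an element of $\Sym^0_s$ is therefore holomorphic if and only if the other is. Writing $C(\cdot)$ for centralizers in $\mathrm{Diff}(\C,0)$ and $h_{D,s}$ for the local holonomy, we get
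\[
\Sym_D=C(H_D),\qquad\Sym_s\simeq C(h_{D,s})/\langle h_{D,s}\rangle .
\]
This is the group-graph of \cite[\S5]{MMS}, except that there $C(H_D)$ is divided by $H_D$ when $D$ is not branching. In that case $H_D$ acts trivially on cocycles, so $H^1$ is the same.

\begin{proof}[Proof of Theorem~\ref{B}]
Let $(\G,g)\in\SL(\F)$. After an isotopy, $g$ is the restriction of a plumbing map $\Theta$, because it preserves self-intersections. The analytic conjugacies of the holonomies give framed, transversely holomorphic conjugacies $\chi_D:N_D\to\Theta(N_D)$ covering $g$. At an edge $s=D\cap D'$, let $\Psi_{D,s}$ be a holomorphic local conjugacy with trace $\chi_D$. Put
\[
c_s=[\Psi_{D,s}^{-1}\Psi_{D',s}]\in\Sym_s .
\]
Every cocycle of $\Sym$ arises in this way. One reglues neighborhoods of the components by holomorphic local automorphisms and blows down, as in \cite[\S4]{MMS}. That construction uses neither (TR) nor (TC).

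Take two marked foliations, with data $\Theta_j$, $\chi^j_D$ and $c^j_s$ for $j=1,2$. We claim that they are equivalent if and only if there is a coherent system over $\Theta_2\Theta_1^{-1}$. One direction is Proposition~\ref{glue}. Conversely, let $\Phi$ be an equivalence. On the fibre over $o\in D^\circ$, apply $\Phi$ and then the holonomy along the track of $o$ under the isotopy. This defines $\Phi_D$. The isotopy fixes each singular point $s$, so $\Phi_D$ represents a trace of the germ of $\Phi$ at $s$. Hence the system is coherent.

Any family of framed conjugacies over $\Theta_2\Theta_1^{-1}$ can be written $\Phi_D=\chi_D^2\,a_D\,(\chi_D^1)^{-1}$ with $a_D\in\Sym^0_D$. By Lemma~\ref{trace}, it is coherent exactly when
\begin{equation}\label{cob}
c^1_s=\rho_D^s(a_D)^{-1}\,c^2_s\,\rho_{D'}^s(a_{D'})
\end{equation}
for every edge. So the two marked foliations are equivalent if and only if $\iota[c^1]=\iota[c^2]$.
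\end{proof}

\section{Weakly non-degenerate foliations}\label{secnd}

We use three classical facts about a finitely generated non-abelian group $H\subset\mathrm{Diff}(\C,0)$.
\begin{itemize}
\item If $H$ is not solvable, it is topologically rigid \cite{N}.
\item If $H$ is solvable, there are $k\ge1$ and a formal coordinate $z$ such that $H$ acts on $w=z^{-k}$ by affine maps \cite{CM,Lo}.
\item This coordinate converges, unless the subgroup of $H$ tangent to the identity is cyclic \cite{CM}.
\end{itemize}

\begin{lema}\label{flow}
Let $H$ be solvable and non-abelian, and let $h\in H$ have a multiplier that is not a root of unity. Then $z$ can be chosen convergent and linearizing $h$. Let $a$ be a germ of homeomorphism commuting with $H$. If $|h'(0)|=1$, then $a$ is holomorphic. Otherwise $a$ commutes with the local real flow of $b\,\partial_w$ for some $b\ne0$.
\end{lema}
\begin{proof}
The elements tangent to the identity form a non-zero group of translations of $w$. It is stable under multiplication by $A^{\pm1}$, where $A=h'(0)^{-k}$. So it is not cyclic, and $z$ converges. After a translation of $w$, the map $h$ is linear. We may assume $|h'(0)|\le1$.

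Let $g\in H$ be one of these translations, by $t\ne0$. The germ $a$ commutes with $g$ and $h$ on a small disc, which $h$ maps into itself. So on a fixed disc it commutes with every $h^{-m}gh^m$, $m\ge0$, that is, with the translations by $A^{-m}t$.

If $|A|=1$, these numbers are dense in a circle, and every small complex number is a sum of two points of this circle. Then $a$ commutes with all small translations, so it is holomorphic. If $|A|>1$, they tend to $0$. Let $b$ be a limit of their directions. Iterating and passing to the limit shows that $a$ commutes with the translations by small real multiples of $b$.
\end{proof}

The map $\iota$ is the product of maps $\iota_\CC$ over the cut-components.

\begin{prop}\label{inj}
The map $\iota_\CC$ is injective in each of the following cases:
\begin{enumerate}[(1)]
\item $\CC$ has at most one branching component;
\item $\CC$ has a component with topologically rigid holonomy;
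\item $\CC$ contains a singular chain with non-periodic local holonomies whose two ends have non-abelian holonomy.
\end{enumerate}
\end{prop}

Under (TR), cases (1) and (2) cover all cut-components. So $\Mod^0(\F)\simeq H^1(\A,\Sym)$ under (TR) alone, and $\Mod^0(\F)$ is the moduli space of \cite{MMS} when (TC) holds as well.

\begin{proof}
In case (1), root the tree at the branching component, if there is one. At every other vertex $H_D=\langle h_{D,s}\rangle$, so $\rho_D^s$ is onto. Moving away from the root we can trivialize any cocycle. The source of $\iota_\CC$ is a point.

In the other cases, let \eqref{cob} hold on $\CC$ with $c^1$ and $c^2$ holomorphic. If $a_D$ is holomorphic, \eqref{cob} shows that its neighbors are too. So it suffices to find one holomorphic $a_D$. This settles case (2).

In case (3), let $D_0,\dots,D_\ell$ be the chain and put $s_j=D_{j-1}\cap D_j$. We may assume that $H_{D_0}$ and $H_{D_\ell}$ are solvable. Let $\lambda_j$ be the index at $s_j$ along $D_{j-1}$. Since $\lambda_{j+1}=D_j\cdot D_j-1/\lambda_j$, the $\lambda_j$ are all real irrational, all rational, or all non-real. By negative definiteness of the intersection form, the system
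\begin{equation}\label{chain}
r_{j-1}+(D_j\cdot D_j)\,r_j+r_{j+1}=0,\qquad0<j<\ell,
\end{equation}
has no non-zero solution with $r_0=r_\ell=0$.

\emph{Real irrational indices.} Lemma~\ref{flow} shows that $a_{D_0}$ is holomorphic.

\emph{Rational indices.} We show that this case does not occur. Each $s_j$ is a non-linearizable resonant saddle. Its formal normal form has a first integral
\[
(x^py^q)^{-m}+r'\log x+r''\log y,\qquad(r',r'')\ne(0,0),
\]
and its holonomies are formally conjugate to those of this model \cite{MR}. On the transversal to $\{y=0\}$ we thus get a formal meromorphic form $\omega$, invariant by the holonomy, with residue $r''$. The lifted holonomy adds $-2\pi ir'$ to a primitive of $\omega$.

An invariant form is unique up to a constant factor, since a non-periodic germ has no non-constant invariant formal function. We can therefore scale these first integrals successively so that they give one form $\omega_j$ on the transversal of each $D_j$. Let $r_j$ be its residue. For $0<j<\ell$, the two lifted holonomies of $D_j$ add $-2\pi ir_{j-1}$ and $-2\pi ir_{j+1}$ to a primitive of $\omega_j$. Their composition is the translation of $\log z$ by $2\pi i\,D_j\cdot D_j$. So $(r_j)$ is a non-zero solution of \eqref{chain}.

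At each end, the local holonomy is an affine map of $w$ of infinite order whose linear part is a root of unity. It is therefore a translation. So $\omega_0$ and $\omega_\ell$ are multiples of the respective forms $dw$, and $r_0=r_\ell=0$. This is a contradiction.

\emph{Non-real indices.} Let $\zeta_j$ be the logarithm of a coordinate on the transversal of $D_j$ that linearizes its local holonomies along the chain. At $s_j$, the leaf space of the universal covering of the linear model is $\C$, with $\zeta_{j-1}=-\lambda_j\zeta_j+\text{const}$. We identify all these planes.

The meridian of $D_j$ acts on $\zeta=\zeta_0$ as a translation by some $r_j$. These numbers satisfy \eqref{chain}, and any two consecutive ones generate the same lattice $\Lambda$. If $r_0/r_\ell$ were real, the numbers $\im(r_j/r_0)$ would be a non-zero solution of \eqref{chain} vanishing at both ends. Hence $\zeta_\ell=\nu\zeta+\text{const}$ with $\nu\notin\R$.

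A lift of $a_{D_j}$ commutes with $\Lambda$, so it extends from a half-plane to a homeomorphism of $\C$. This extension is the action of the corresponding local automorphisms on the leaf space. Holomorphic cocycles act by translations. By \eqref{cob}, the lift of $a_{D_\ell}$ is thus the lift $\wt a$ of $a_{D_0}$ composed on both sides with translations.

Apply Lemma~\ref{flow} at both ends, and normalize $w=\text{const}\cdot e^{-k\zeta}$ so that $b=1$. The affine coordinate at the other end is a multiple of $w^{k'\nu/k}$, with $k'\ge1$. We obtain two properties. On one half-plane, $\wt a$ commutes with the real flow of $\partial_w$. On another, it conjugates the real flows of $e_1w^{\beta}\partial_w$ and $e_2w^{\beta}\partial_w$, where $e_1e_2\ne0$ and $\beta=1-k'\nu/k\notin\R$. As $\nu\notin\R$, the two half-planes meet in a sector.

In this sector, write $w=\xi+i\eta$. Locally $\wt a(w)=w+g(\eta)$. Off the lines $\im(e_1w^\beta)=0$ of the $\zeta$-plane, the two flows give real analytic coordinates. So $g$ is real analytic there, and
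\[
e_1w^\beta+g'(\eta)\im(e_1w^\beta)=e_2\big(w+g(\eta)\big)^\beta .
\]
Fix $\eta$ such that neither $w$ nor $w+g(\eta)$ is real; locally this excludes at most two values. Continue the identity analytically to $\xi\to+\infty$ and divide by $\xi^\beta$. Every term has a limit, except one of the form $g'(\eta)\,\xi^{\bar\beta-\beta}(e+o(1))$ with $e\ne0$. Since $\xi^{\bar\beta-\beta}$ has modulus one and no limit, $g'(\eta)=0$.

Thus the continuous map $\wt a$ is holomorphic in the sector off a discrete family of lines, hence in the whole sector. The sector contains a fundamental domain of $\Lambda$. So $a_{D_0}$ is holomorphic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
A cut-component with two branching components contains a singular chain. So every cut-component falls under case (1) or case (3), and $\iota$ is injective. By Theorem~\ref{B}, $\Mod^0(\F)\simeq H^1(\A,\Sym)$.

The computation of this set in \cite[\S\S6--7]{MMS} uses only weak non-degeneracy. We recall it. Eliminating the non-branching vertices leaves one abelian group $C(h)/\langle h\rangle$ for each singular chain, where $h$ is one of its local holonomies. Their sum is divided by the image $Z$ of $\prod C(H_D)$ over the branching components. The group $Z$ is finite because these $H_D$ are non-abelian. Finally, $C(h)/\langle h\rangle$ is $\C^*/\alpha^\Z$ if $h$ is linearizable, the product of $\C^*$ and a finite group if $h$ is resonant normalizable, and finite if $h$ is resonant non-normalizable. In the remaining case $C(h)$ is a totally disconnected subgroup of $\mathbb U(1)$.
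\end{proof}

\section{Examples}\label{secex}

Put $w=1/z$ and $q=e^{2\pi}$. Let $H$ be the group generated by $w\mapsto qw$ and $w\mapsto qw+1$. It commutes with the connected group $\mathcal L$ of the orientation preserving $\R$-linear maps of the $w$-plane that fix $1$. So $H$ is not topologically rigid. Let $T=\C^*/q^\Z$. The foliations below exist by Lins Neto's theorem \cite{LN}, which realizes holonomy representations with linearizable local generators and compatible indices.

\medskip
$\bullet$ \emph{Example 1: weakly non-degenerate but not rigid.} Take two components of self-intersections $-1$ and $-2$. Give them the indices $(i,\,i,\,-1-2i)$ and $(-i,\,-i,\,-2+2i)$, the first index being at the corner, and the holonomy group $H$. Condition (TR) fails. Since $C(H)$ is trivial, Theorem~\ref{C} gives $\Mod^0(\F)\simeq T$.

\medskip
$\bullet$ \emph{Example 2: a moduli space that is not a quotient group.} Take a chain $D,D_1,D'$ of self-intersections $-1,-3,-1$. Give $D$ and $D'$ the indices $(i,\,i,\,-1-2i)$ and the holonomy group $H$, with $w\mapsto qw$ at the corner. Give $D_1$ a linear holonomy group, with index $-i$ at both corners and $-3+2i$ at a third point. No local holonomy is periodic, so $\F$ has finite type.

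The holonomy of $D_1$ is cyclic, and its three lifted generators are translations in $2\pi i(\Z+i\Z)$. Hence, for both group-graphs, the two restriction maps at $D_1$ are onto and have the same kernel. We may therefore merge the two edges. With a suitable origin on $T$ this gives
\[
H^1(\A,\Sym)=T,\qquad H^1(\A,\Sym^0)=G\backslash K/G .
\]
Here $K$ is the group of homeomorphisms of $T$ acting trivially on $\pi_1(T)$, and $G\supset\mathcal L$ is the image of $\Sym^0_D$. The map $\iota$ sends $t$ to the class of $m_t:w\mapsto tw$.

By the proof of Lemma~\ref{flow}, an element of $\Sym^0_D$ commutes with real translations. It also commutes with $w\mapsto qw$, so it fixes both real half-axes pointwise near infinity. Thus $G$ fixes pointwise the two circles $\R^*/q^\Z$ and preserves each of the two complementary annuli.

If $g_1m_t=m_{t'}g_2$ with $g_1,g_2\in G$, then evaluation at $1$ gives $t'=g_1(t)$. Conversely, let $t$ and $t'$ lie in the same annulus. Some $g_1\in\mathcal L$ sends $t$ to $t'$, and then $m_{t'}^{-1}g_1m_t\in\mathcal L$. By Theorem~\ref{B}:
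\begin{itemize}
\item[-] \emph{$\Mod^0(\F)$ is the elliptic curve $T$ with each of the two open annuli $\{\im t>0\}$ and $\{\im t<0\}$ collapsed to a point.}
\end{itemize}
The fibres of $\iota$ have different cardinalities, so they are not the cosets of a subgroup. This foliation fails to be weakly non-degenerate only because $H_{D_1}$ is abelian. The non-abelian hypothesis in Theorem~\ref{C} therefore cannot be dropped.

\end{document}
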